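# Asymptotic stability and slow modulation of solitary waves in Hamiltonian PDEs, with application to capillary fluids

Claude

*Autonomous unpublished manuscript*

**Abstract.** The diffuse interfaces of the Euler–Korteweg system are known to be orbitally stable, and so are its solitary waves under Boussinesq's convexity condition. We prove that these waves are asymptotically stable in the energy space, whatever the pressure law, the capillarity and the amplitude. The perturbation obeys a local energy decay estimate that is uniform in the life span, and every global solution starting near the wave converges to a traveling wave throughout the subsonic region. We also prove that a stable solitary wave carried by a slowly varying flow follows the zero-wavenumber modulated equations on their natural time scale. The key is that the linearized operator never has a nonzero embedded eigenvalue. The same results hold for quasilinear Korteweg–de Vries equations. As an application, nonvanishing subsonic dark solitons that satisfy the convexity condition are asymptotically stable, for Schrödinger equations with an arbitrary smooth nonlinearity.

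## 1. Introduction

The one-dimensional motion of an inviscid fluid with internal capillarity, such as a liquid–vapor mixture or a superfluid, is governed by the Euler–Korteweg system
$$
\partial_t\rho+\partial_x(\rho u)=0,\qquad \partial_tu+u\partial_xu+\partial_x\big(F'(\rho)-K(\rho)\rho_{xx}-\tfrac12K'(\rho)\rho_x^2\big)=0 .\tag{1}
$$
Away from vacuum one may use the specific volume $v=1/\rho$ and the mass coordinate $y$, defined by $dy=\rho\,dx-\rho u\,dt$. With $f=vF$ and $\kappa=\rho^5K$, the system becomes
$$
\partial_tv=\partial_yu,\qquad \partial_tu=\partial_y\big(f'(v)-\kappa(v)v_{yy}-\tfrac12\kappa'(v)v_y^2\big).\tag{2}
$$
We only assume that $f$ and $\kappa>0$ are smooth on an open interval $I$. The pressure $-f'$ need not be monotone or convex.

**Abstract framework.** Following Benzoni-Gavage, Noble and Rodrigues [7], we call the space variable $x$ again and write
$$
\partial_t\mathbf U=\partial_x\mathbf J\,\mathsf E\mathcal H[\mathbf U],\qquad \mathcal H=h(\mathbf U)+\tfrac12\kappa(v)v_x^2,\tag{3}
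$$
where $\mathsf E$ is the variational derivative. We consider two cases:

- (EK), which is system (2): $\mathbf U=(v,u)$, $h=f(v)+\frac12u^2$, $\mathbf J=\begin{pmatrix}0&1\\1&0\end{pmatrix}$;
- (qKdV), the quasilinear Korteweg–de Vries equation: $\mathbf U=v$, $h=f$, $\mathbf J=1$.

In both cases $\mathbf J^{-1}=\mathbf J$, and the impulse $Q(\mathbf U)=\frac12\mathbf U\cdot\mathbf J\mathbf U$ obeys
$$
\partial_tQ(\mathbf U)=\partial_x\big(\mathbf U\cdot\mathsf E\mathcal H[\mathbf U]+\kappa(v)v_x^2-\mathcal H\big).\tag{4}
$$

**Examples.** For constant $\kappa$, (EK) is the generalized "good" Boussinesq equation. With a van der Waals pressure it is a standard model of phase transitions. For $K=1/(4\rho)$, that is $\kappa=1/(4v^4)$, system (1) is the fluid form of the nonlinear Schrödinger equation.

The families of periodic waves of (3) are bounded, at zero wavenumber, by solitary waves and kinks. The main result of [7] is that weak hyperbolicity of Whitham's modulated equations is necessary for the spectral stability of a periodic wave. That work takes its lead from dissipative systems, where two nonlinear statements are available: stable waves attract nearby solutions [19], and slowly modulated waves follow the modulated equations [15]. For (3), the general nonlinear results concern orbital stability [4, 5, 10, 16]. The recent stability theorem for cnoidal waves under localized perturbations [11] uses integrability. Our purpose is to prove both nonlinear statements at zero wavenumber, for the whole class (3).

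Asymptotic stability is well understood for the semilinear Korteweg–de Vries equations. Pego and Weinstein [26] proved it in weighted spaces under a spectral hypothesis. Martel and Merle [22, 23] proved it in the energy space, for general nonlinearities along the branch of solitons that starts from zero amplitude.

Much less is known for (EK). Bethuel, Gravejat and Smets [9] treated the dark solitons of the cubic Schrödinger equation by using their explicit form, and Cuccagna and Jenkins [14] did so by inverse scattering. Berthoumieu [8] reached more general Schrödinger nonlinearities at speeds near the speed of sound. Maulén and Muñoz [24] treated the Boussinesq equation with power nonlinearities in a range of speeds. The energy-space proofs all require a positive virial form, whose positivity depends on the particular wave. To our knowledge, no result covered general laws and arbitrary amplitudes, even for the Schrödinger equation.

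In Section 2 we show that the linearized operator has no nonzero imaginary eigenvalue (Theorem 1). The proof exhibits three Hermitian forms that increase along any decaying solution of the eigenvalue equation, for all $f$ and $\kappa$.

In Section 3 we deduce a nonlinear local energy decay estimate. We start from a large-scale virial estimate, as do Kowalczyk, Martel and Muñoz [20]. Their second virial estimate is replaced by a Fourier transform in time and a compactness argument, in the spirit of linear local energy decay theory [25]. Asymptotic stability (Theorem 2) and the validity of the modulated equations (Theorem 3) follow. The use of local decay to control a slowly driven soliton comes from Holmer's work on KdV with a potential [18].

Section 4 is devoted to fluids and to dark solitons (Theorem 4).

As in [4, 5], the general theorems apply to solutions for as long as they exist. Global existence near the waves is checked in Section 4 for the two examples above, and is not addressed for other capillarities. Sonic waves, waves that touch vacuum and degenerate solitary waves are excluded. We prove nothing about periodic waves.

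## 2. Traveling waves and their linearization

### 2.1 General material

**Traveling wave solutions.** A speed $c$ is *subsonic* for a state $\mathbf m$, with first component $m$, if $\nabla^2h(\mathbf m)+c\mathbf J$ is positive definite. This means $c^2<f''(m)$ for (EK), and $c>-f''(m)$ for (qKdV).

We consider nonconstant waves $\mathbf m+\mathbf S(x-ct)$ such that $\mathbf S(-\infty)=0$, $\mathbf S$ has a limit at $+\infty$, and $c$ is subsonic for both end states. The profile solves
$$
\mathsf E\mathcal H[\mathbf m+\mathbf S]-\nabla h(\mathbf m)+c\mathbf J\mathbf S=0.\tag{5}
$$
The first component $V$ of $\mathbf m+\mathbf S$ satisfies $\frac12\kappa(V)V'^2=g(V)$. Here $g(m)=g'(m)=0$, and $g''=f''-c^2$ for (EK), $g''=f''+c$ for (qKdV). The end states are saddle points of the profile equation, and there are two possibilities.

- The wave is a *kink*, or diffuse interface, and $V'$ never vanishes.
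- The wave is *solitary*. After a translation, $V$ is even and $V'$ vanishes only at $0$.

In the second case $V(0)$ is a simple zero of $g$. The wave therefore belongs to a smooth family $\mathbf S(x;c,\mathbf m)$, which decays exponentially with all its derivatives. Set
$$
\mathcal F_c[\mathbf U]=\int\big(\mathcal H[\mathbf U]-h(\mathbf m)-\nabla h(\mathbf m)\cdot(\mathbf U-\mathbf m)+cQ(\mathbf U-\mathbf m)\big)dx .
$$
Boussinesq's moment of instability is $\Theta(c,\mathbf m)=\mathcal F_c[\mathbf m+\mathbf S]=\int\kappa(V)V'^2dx$. By (5),
$$
\Theta_c=\int Q(\mathbf S)\,dx,\qquad \nabla_{\mathbf m}\Theta=-\big(\nabla^2h(\mathbf m)+c\mathbf J\big)\int\mathbf S\,dx.\tag{6}
$$

**Energy solutions.** The energy space $\mathbb H$ is $H^1\times L^2$ for (EK) and $H^1$ for (qKdV). We denote by $w$ the first component of $W\in\mathbb H$, by $\langle\cdot,\cdot\rangle$ the $L^2$ pairing, and we put
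$$
e(W)=|W|^2+|w_x|^2,\qquad \|W\|^2=\int e(W)\,dx .
$$
An *energy solution* is a function $\mathbf U\in\mathbf U^\flat+C([0,T_*);\mathbb H)$, with $v$ valued in $I$, that satisfies (3) and (4) in the sense of distributions and conserves $\mathcal F_c$. Either $\mathbf U^\flat=\mathbf m$, and conservation is required for every $c$, or $\mathbf U^\flat$ is the profile of a kink of speed $c$. Smooth solutions, such as those of [3], are energy solutions. So are their limits in $\mathbf U^\flat+C([0,T_*);\mathbb H)$.

**Linearized problem.** Let $\mathbf A$ be the Hessian of $\mathcal F_c$ at the profile. In the frame of the wave, the linearized operator is $\mathcal A=\partial_x\mathbf J\mathbf A$, which is bounded from $\mathbb H$ to $H^{-2}$. Let $L$ be the Hessian of $\int(g(v)+\frac12\kappa(v)v_x^2)dx$ at $V$. It is the sum of $-\partial_x\kappa(V)\partial_x$ and a real potential, and $LV'=0$. For (qKdV) we have $\mathbf A=L$. For (EK),
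$$
\mathbf A(w,w_2)=\big(Lw+c(w_2+cw),\ w_2+cw\big).
$$
Hence $\ker\mathbf A$ is spanned by $\mathbf S_x$. For a solitary wave, differentiating (5) and (6) gives
$$
\mathbf A\mathbf S_c=-\mathbf J\mathbf S,\qquad \langle\mathbf S_c,\mathbf J\mathbf S\rangle=\Theta_{cc}.\tag{7}
$$
Put $\Pi W=\langle W,\mathbf S_x\rangle$ for a kink, and $\Pi W=(\langle W,\mathbf S_x\rangle,\langle W,\mathbf J\mathbf S\rangle)$ for a solitary wave. For kinks, and for solitary waves with $\Theta_{cc}>0$, one has the classical inequality (Appendix A)
$$
\langle\mathbf AW,W\rangle\gtrsim\|W\|^2\qquad\text{if }\Pi W=0.\tag{8}
$$

**Modulated equations.** In the slow variables $(T,X)=(\varepsilon t,\varepsilon x)$, Whitham's system formally decouples at zero wavenumber [6]. The mean flow solves the dispersionless equations
$$
\partial_T\mathbf M=\partial_X\mathbf J\nabla h(\mathbf M),\tag{9}
$$
and the speed solves $\partial_T\Theta_c+\partial_X(c\Theta_c-\Theta)=0$. Along a characteristic $X=\Xi(T)$, where $\Xi'=c$, the latter equation reads
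$$
\frac{d}{dT}\,\Theta_c\big(\Xi',\mathbf M(T,\Xi)\big)=\nabla_{\mathbf m}\Theta\big(\Xi',\mathbf M(T,\Xi)\big)\cdot\mathbf M_X(T,\Xi).\tag{10}
$$
Thus the solitary wave should move like a particle whose Lagrangian is the moment of instability. Our proofs do not use this formal derivation.

### 2.2 Absence of embedded eigenvalues

The essential spectrum of $\mathcal A$ fills the imaginary axis. An eigenvalue embedded in it would give a localized oscillation that never decays under the linearized flow.

**Theorem 1.** *Consider any solitary wave or kink of (3). If $W$ belongs to the complexification of $\mathbb H$ and $\mathcal AW=i\omega W$ with $\omega\in\mathbb R\setminus\{0\}$, then $W=0$.*

*Proof.* Suppose $W\ne0$. By conjugation we may assume $\omega>0$.

*Step 1: a common form.* For (EK), set $(\zeta,\eta)=\mathbf AW$, $j=-c$ and $\theta=1$. For (qKdV), set $\eta=Lw$, $\zeta=\eta/2$, $j=1/2$ and $\theta=0$. In both cases
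$$
Lw=\zeta+j\eta,\qquad \eta_x=i\omega w,\qquad \zeta_x=j\eta_x+i\theta\omega\eta .\tag{11}
$$
These equations imply $\eta,\zeta\in H^1$ and $w\in H^3$. In particular, $w,w_x,\eta,\zeta$ tend to zero at infinity. We regard (11) as a first-order system for $(w,w_x,\eta,\zeta)$, from which $\zeta$ is eliminated when $\theta=0$.

*Step 2: behavior at $-\infty$.* Put $\kappa_0=\kappa(m)$ and $k=(g''(m)/\kappa_0)^{1/2}$. As $x\to-\infty$ we have $V''/V'\to k$, and the coefficients of $L$ converge exponentially to those of $\kappa_0(k^2-\partial_x^2)$. The exponents $\mu$ of the limiting system are the roots of
$$
\kappa_0\mu(\mu^2-k^2)=\theta\omega^2/\mu-2ij\omega.\tag{12}
$$
Write $\mu=i\ell$. For $\theta=1$, the equation is $\kappa_0\ell^2(\ell^2+k^2)-2j\omega\ell-\omega^2=0$. This polynomial is strictly convex and negative at $0$, so it has exactly two real roots, both simple. For $\theta=0$, the equation is $\kappa_0\ell(\ell^2+k^2)=\omega$, which has exactly one real root, also simple. In both cases the other two roots are complex conjugates.

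Thus all exponents are simple, and exactly one, $\mu=r+is$, has $r>0$. By Levinson's theorem [13, Ch. 3, Thm. 8.1], an integrable perturbation of a constant system with simple eigenvalues has a basis of solutions asymptotic to the exponential ones. The solutions that vanish at $-\infty$ therefore form a complex line, and along ours
$$
\frac{w_x}w\to\mu,\qquad \frac\eta w\to\frac{i\omega}\mu,\qquad \frac\zeta\eta\to j+\frac{i\theta\omega}\mu\qquad (x\to-\infty).
$$
The real and imaginary parts of (12) give
$$
\kappa_0(r^2-3s^2-k^2)=\frac{\theta\omega^2}{|\mu|^2},\qquad -2j\omega=\kappa_0s\,(4r^2-4s^2-2k^2).
$$
The first relation shows that the last bracket is positive. So $js<0$ unless $j=0$, in which case $\theta=1$. We conclude that
$$
r^2\ge k^2+3s^2,\qquad r>k,\qquad js\le0,\qquad js<0\ \text{ if }\theta=0.\tag{13}
$$

*Step 3: three Hermitian forms.* Let $z=\pm V'$, with the sign chosen so that $z>0$ on $(-\infty,x_0)$. Here $x_0=0$ for a solitary wave and $x_0=+\infty$ for a kink. Write $\kappa$ for $\kappa(V)$ and set
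$$
\psi=\kappa\,(z_xw-zw_x),\qquad \varphi=i\omega w/z .
$$
Since $Lz=0$, we have $\psi_x=zLw$. On $(-\infty,x_0)$, system (11) becomes
$$
\eta_x=z\varphi,\quad \psi_x=z(\zeta+j\eta),\quad \varphi_x=-\frac{i\omega\psi}{\kappa z^2},\quad \zeta_x=jz\varphi+i\theta\omega\eta.\tag{14}
$$
It follows that $\Sigma=\operatorname{Re}(\bar\psi\varphi-\bar\zeta\eta)$ is constant. It tends to zero at $-\infty$, so $\Sigma=0$. Define
$$
a_0=\operatorname{Im}(\bar\eta\psi),\qquad a_1=\operatorname{Im}(\bar\varphi\psi+\bar\eta\zeta),\qquad a_2=\operatorname{Im}(\bar\varphi\zeta).
$$
When these are differentiated using (14), all the terms containing $j$ cancel:
$$
a_0'=za_1,\qquad a_1'=2za_2+\omega\Big(\frac{|\psi|^2}{\kappa z^2}+\theta|\eta|^2\Big),\qquad a_2'=\omega\Big(\frac{\operatorname{Re}(\bar\psi\zeta)}{\kappa z^2}+\theta\operatorname{Re}(\bar\eta\varphi)\Big).\tag{15}
$$
The sign of $a_2'$ is determined by two identities, which hold for any four complex numbers:
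$$
\begin{aligned}
a_1\operatorname{Re}(\bar\psi\zeta)&=a_2|\psi|^2+a_0|\zeta|^2-\Sigma\operatorname{Im}(\bar\psi\zeta),\\
a_1\operatorname{Re}(\bar\eta\varphi)&=a_2|\eta|^2+a_0|\varphi|^2-\Sigma\operatorname{Im}(\bar\eta\varphi).
\end{aligned}\tag{16}
$$
By homogeneity and continuity, it suffices to check the first for $\psi=1$ and the second for $\eta=1$. Denote real and imaginary parts by subscripts $1$ and $2$. For $\psi=1$,
$$
a_0=-\eta_2,\quad a_1=\eta_1\zeta_2-\eta_2\zeta_1-\varphi_2,\quad a_2=\varphi_1\zeta_2-\varphi_2\zeta_1,\quad \Sigma=\varphi_1-\eta_1\zeta_1-\eta_2\zeta_2,
$$
so that $a_1\zeta_1-a_2-a_0|\zeta|^2=-\zeta_2\Sigma$. For $\eta=1$,
$$
a_0=\psi_2,\qquad a_1=\varphi_1\psi_2-\varphi_2\psi_1+\zeta_2,\qquad \Sigma=\varphi_1\psi_1+\varphi_2\psi_2-\zeta_1,
$$
so that $a_1\varphi_1-a_2-a_0|\varphi|^2=-\varphi_2\Sigma$.

Since $\Sigma=0$, (15) and (16) show that $a_0,a_1,a_2$ are nondecreasing wherever all three are positive. Once positive, they therefore remain so up to $x_0$.

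*Step 4: positivity at $-\infty$.* Step 2 gives the limits
$$
\frac{a_0}{z|w|^2}\to\kappa_0\omega\frac{r^2-s^2-kr}{|\mu|^2},\qquad
\frac{a_1}{|w|^2}\to\kappa_0\omega(r-k)+\frac{\theta\omega^3r}{|\mu|^4},
$$
$$
\frac{za_2}{|w|^2}\to\omega^2\Big(\frac{-js}{|\mu|^2}+\frac{\theta\omega(r^2-s^2)}{|\mu|^4}\Big).
$$
All three are positive by (13). For the first, note that $r^2-s^2-kr>\frac12(r^2-k^2)-s^2\ge0$. Hence $a_0$ is positive and increasing on the whole of $(-\infty,x_0)$.

*Step 5: conclusion.* For a kink, $a_0$ tends to zero at $+\infty$, which is a contradiction.

For a solitary wave, (11) is invariant under $(w,\eta,\zeta)(x)\mapsto(\bar w,\bar\eta,\bar\zeta)(-x)$. The eigenspace is a complex line by Step 2. After multiplication by a number of modulus one, our solution is therefore fixed by this antilinear involution. Then $\eta(0)$ and $\psi(0)=\kappa z_x(0)w(0)$ are real. So $a_0(0)=0$, which is again a contradiction. ∎

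We use Theorem 1 through the following inequality. Fix a small $\nu>0$ and put $q(x)=\operatorname{sech}(\nu x)$. We choose $\nu$ so that $\mathbf S_x$, and $\mathbf S$ itself for a solitary wave, are $O(q^5)$ together with their derivatives in $x$ and in the parameters. Define
$$
\|W\|_{\rm loc}^2=\int q^2e(W)\,dx,\qquad \|W\|_*=\|qW\|_{L^2\times H^{-1}},
$$
with $\|W\|_*=\|qw\|_{L^2}$ for (qKdV). Weak convergence in $\mathbb H$ implies convergence for $\|\cdot\|_*$.

**Proposition 1.** *Consider a kink, or a solitary wave with $\Theta_{cc}\ne0$. For each $\beta>0$ there is $C_\beta$ such that, for all complex $W\in\mathbb H$, $\omega\in\mathbb R$ and $\alpha\in\mathbb C$,*
$$
\|W\|_*\le\beta\|W\|+C_\beta\big(\|i\omega W-\mathcal AW-\alpha\mathbf S_x\|_{H^{-2}}+|\Pi W|\big).\tag{17}
$$

*Proof.* Otherwise there are $W_n,\omega_n,\alpha_n$ with $\|W_n\|=1$ and $\|W_n\|_*\ge\beta$, for which the bracket tends to zero. Along a subsequence, $W_n\rightharpoonup W$ with $W\neq0$ and $\Pi W=0$. It suffices to show that $W\in\mathbb C\mathbf S_x$, since $\Pi W=0$ then forces $W=0$.

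If $|\omega_n|\to\infty$, then $W_n-\frac{\alpha_n}{i\omega_n}\mathbf S_x\to0$ in $H^{-2}$, and we are done. Otherwise we may assume $\omega_n\to\omega$. Then $\alpha_n$ is bounded, and in the limit $i\omega W=\mathcal AW+\alpha\mathbf S_x$. If $\omega\ne0$, we apply Theorem 1 to $W-\frac{\alpha}{i\omega}\mathbf S_x$.

If $\omega=0$, then $\mathbf{JA}W+\alpha\mathbf S$ is constant. As $\mathbf AW\in H^{-1}$, this constant is zero and $\alpha\mathbf S(+\infty)=0$. For a kink this gives $\alpha=0$. For a solitary wave, (7) gives $W-\alpha\mathbf S_c\in\mathbb C\mathbf S_x$, hence $\alpha\Theta_{cc}=\langle W,\mathbf{JS}\rangle=0$. In both cases $\mathbf AW=0$, so $W\in\mathbb C\mathbf S_x$. ∎

## 3. Nonlinear dynamics

### 3.1 Modulation parameters

We treat two situations together.

- In the first, $\varepsilon=0$ and $\mathbf M\equiv\mathbf m$ is constant. The wave is a kink, or a solitary wave with $\Theta_{cc}\ne0$.
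- In the second, $\varepsilon>0$ is small and the wave is solitary, with $\Theta_{cc}\ne0$. The background $\mathbf M\in\mathbf M_\infty+C^\infty([0,T_0];H^\infty)$ solves (9), and its first component stays in a compact subset of $I$.

Given $\xi(t)$, put $\widetilde{\mathbf M}(t,x)=\mathbf M(\varepsilon t,\varepsilon(x+\xi(t)))$ and $\mathbf m(t)=\widetilde{\mathbf M}(t,0)$. We decompose an energy solution as
$$
\mathbf U(t,x+\xi(t))=\widetilde{\mathbf M}(t,x)+\mathbf S(x;c(t),\mathbf m(t))+W(t,x),\qquad \Pi W=0.\tag{18}
$$
For a kink, $c$ is kept fixed. The objects $\mathbf S,V,\mathbf A,\Pi$ refer to the parameters at time $t$, which range in a compact set.

At $W=0$ and $\varepsilon=0$, the Jacobian of $\Pi W$ with respect to $(\xi,c)$ is triangular, with diagonal entries $\|\mathbf S_x\|_{L^2}^2$ and $-\Theta_{cc}$. Only the first entry is present for a kink. The implicit function theorem thus provides (18) for as long as $W$ remains small. The functions $\xi,c$ are $C^1$, because $\partial_t\mathbf U$ is continuous with values in $H^{-2}$.

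Let $\mathcal G(t,x,W,p)$ be the remainder of the first-order Taylor expansion of $\mathcal H+c(t)Q$ at $\widetilde{\mathbf M}+\mathbf S$, where $p$ stands for $w_x$. Subscripts on $\mathcal G$ denote partial derivatives. With $\alpha=\dot\xi-c$, equations (3) and (9) give
$$
\partial_tW=\partial_x\mathbf J\,\mathsf E\mathcal G[W]+\alpha\,\partial_x(\mathbf S+W)+R,\qquad R=R_1+R_2,\tag{19}
$$
where
$$
R_1=\partial_x\mathbf J\Gamma-\partial_t\mathbf S,\qquad \Gamma=\mathsf E\mathcal H[\widetilde{\mathbf M}+\mathbf S]-\mathsf E\mathcal H[\widetilde{\mathbf M}]+c\mathbf{JS},\qquad R_2=\partial_x\mathbf J\big(\mathsf E\mathcal H[\widetilde{\mathbf M}]-\nabla h(\widetilde{\mathbf M})\big).
$$
For a kink, $R=0$. In general $\|R_2\|_{H^1}\lesssim\varepsilon^2$. Since $|\widetilde{\mathbf M}-\mathbf m|\lesssim\varepsilon|x|$, equation (5) shows that $\Gamma$ and its $x$-derivatives are $O(\varepsilon q^4)$. Writing $e=e(W)$ and $\langle x\rangle=1+|x|$, we also have
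$$
\mathsf E\mathcal G[W]=\mathbf AW+n_0+\partial_xn_1,\qquad |n_0|\lesssim\varepsilon\langle x\rangle e^{1/2}+e,\qquad |n_1|\lesssim(\varepsilon\langle x\rangle+|w|)e^{1/2}.\tag{20}
$$

Differentiating $\langle W,\mathbf S_x\rangle=0$ gives $|\alpha|\lesssim\|W\|_{\rm loc}+|\dot c|+\varepsilon$. For a solitary wave we also differentiate $\langle W,\mathbf{JS}\rangle=0$. The linear term $\langle\mathbf AW,\mathbf S_x\rangle$ vanishes, so
$$
\frac d{dt}\Theta_c(c,\mathbf m)=-\langle\Gamma,\mathbf S_x\rangle+O\big(\|W\|_{\rm loc}^2+\varepsilon^2+\|W\|_{\rm loc}(|\alpha|+|\dot c|)\big).\tag{21}
$$
The left side equals $\Theta_{cc}\dot c+O(\varepsilon+\varepsilon|\alpha|)$. Therefore
$$
|\alpha|\lesssim\|W\|_{\rm loc}+\varepsilon,\qquad |\dot c|\lesssim\|W\|_{\rm loc}^2+\varepsilon,\qquad |R_1|+|\partial_xR_1|\lesssim(\|W\|^2_{\rm loc}+\varepsilon)\,q^4.\tag{22}
$$

Next we localize the impulse of $W$. Let $\Phi(t,x)$ be bounded, with bounded derivatives. We use (19) and the identity $W_x\cdot\mathsf E\mathcal G=\frac{d}{dx}(\mathcal G-w_x\mathcal G_p)-\mathcal G_x$, and integrate by parts. This gives
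$$
\frac d{dt}\int\Phi Q(W)=\int\Big((\Phi_t-\alpha\Phi_x)Q(W)-\Phi_x\mathcal T-\Phi_{xx}w\,\mathcal G_p+\Phi\,\mathcal G_x\Big)+\langle\Phi\mathbf JW,\alpha\mathbf S_x+R\rangle,\tag{23}
$$
with $\mathcal T=W\cdot\mathcal G_W+2w_x\mathcal G_p-\mathcal G$. Appendix B justifies such identities for energy solutions.

We have $|\mathcal G_p|\lesssim e^{1/2}$. Since $\mathcal H$ is quadratic in $u$ and $v_x$, each cubic term of $\mathcal G$ contains a factor $w$. Taylor's formula yields
$$
\begin{aligned}
\mathcal T&=\tfrac12(w_2+cw)^2+\tfrac32\kappa(V)w_x^2+\tfrac12g''(V)w^2+O\big(q^5|w|e^{1/2}+(|w|+\varepsilon\langle x\rangle)e\big),\\
\mathcal G_x&=\tfrac12\kappa(V)_x\,w_x^2+O\big(q^5|w|(e^{1/2}+e)+\varepsilon e\big).
\end{aligned}\tag{24}
$$
The first square is absent for (qKdV). Because both end states are subsonic, $g''(V)\ge\gamma-Cq^5$. Here and below, $\gamma$ denotes a positive constant that may change from line to line.

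### 3.2 Local energy decay

For $A\ge2/\nu$, put $\chi(x)=\operatorname{sech}(x/A)$ and
$$
Y(t)^2=\int\chi^2e(W)\,dx .
$$
Then $\|W\|_{\rm loc}\le Y$ and $\|\chi W\|\lesssim Y$.

**Proposition 2.** *Fix a kink, or a solitary wave with $\Theta_{cc}\ne0$, with parameters $(c_0,\mathbf m_0)$. For each sufficiently large $A$ there are $\delta_A,C_A>0$ with the following property. Suppose that (18) holds on $[t_0,t_1]$, with $\varepsilon(t_1-t_0)\le1$, and put $D=\sup_{[t_0,t_1]}\|W\|$. If*
$$
\delta:=D+\varepsilon+\sup_{[t_0,t_1]}\big(|c-c_0|+|\mathbf m-\mathbf m_0|\big)\le\delta_A,
$$
*then*
$$
\int_{t_0}^{t_1}Y^2dt\le C_A(D^2+\varepsilon).\tag{25}
$$

*Proof.* Constants without a subscript $A$, including those in $\lesssim$, are independent of $A$.

*Step 1: reduction to the weak norm.* We apply (23) with
$$
\Phi(x)=A\tanh(x/A)\exp b(x),\qquad b=-Nq^3 .
$$
The function $b'$ has the sign of $x$. Put $d=\kappa(V)_x/(3\kappa(V))$, which is $O(q^5)$. Choose $r_0>0$ so small that $|xd|\le\frac12\chi^2$ for $|x|\le r_0$. Then choose $N$ so large that $|b'|\ge|d|$ for $|x|\ge r_0$. Both choices are independent of $A$. They give
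$$
\tfrac32\kappa(V)\Phi'-\tfrac12\kappa(V)_x\Phi=\tfrac32\kappa(V)\exp(b)\big(\chi^2+A\tanh(x/A)(b'-d)\big)\gtrsim\chi^2 .
$$
Moreover,
$$
\chi^2\lesssim\Phi'\lesssim\chi^2,\qquad |\Phi''|\lesssim A^{-1}\chi^2+q^2,\qquad |\Phi|\lesssim\min(|x|,A).
$$
Thus the explicit terms in (24) contribute at most $-\gamma Y^2+C\|W\|_*^2$ to (23).

The localized quadratic errors are bounded by a multiple of $\int q^2|w|e^{1/2}\le\|W\|_*Y$. The function $\Phi\mathbf S_x/q$ is bounded in $H^1$, so $|\langle\Phi\mathbf JW,\mathbf S_x\rangle|\lesssim\|W\|_*$. With (22) we obtain
$$
\frac d{dt}\int\Phi Q(W)\le-\gamma Y^2+C(\delta+A^{-1})Y^2+C(\|W\|_*+\varepsilon)Y+C_A\varepsilon(D^2+\varepsilon).
$$
Since $|\int\Phi Q(W)|\lesssim AD^2$, it follows for large $A$ and small $\delta$ that
$$
\int_{t_0}^{t_1}Y^2dt\le C_1\int_{t_0}^{t_1}\|W\|_*^2dt+C_A(D^2+\varepsilon).\tag{26}
$$
The constant $C_1$ does not depend on $A$.

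*Step 2: the equation for $\chi W$.* Let $\mathcal A_0,\mathbf S_0,\Pi_0$ refer to the fixed wave. By (19),
$$
\partial_t(\chi W)-\mathcal A_0(\chi W)-\alpha\mathbf S_0'=G,
$$
where
$$
G=(\chi\mathcal A\chi^{-1}-\mathcal A_0)(\chi W)+\chi\partial_x\mathbf J(n_0+\partial_xn_1)+\alpha(\chi\mathbf S_x-\mathbf S_0')+\alpha\chi W_x+\chi R .
$$
Conjugation by $\chi$ replaces $\partial_x$ by $\partial_x+A^{-1}\tanh(x/A)$. Hence $\chi\mathcal A\chi^{-1}-\mathcal A_0$ has norm $O(\delta+A^{-1})$ from $\mathbb H$ to $H^{-2}$.

For the second term we use (20), the embedding $L^1\subset H^{-1}$, and
$$
\|\chi e\|_{L^1}+\|\chi we^{1/2}\|_{L^2}\lesssim\delta Y,\qquad \|\varepsilon\langle x\rangle\chi e^{1/2}\|_{L^2}\le C_A\varepsilon .
$$
The last three terms are controlled by (22). Finally, $\Pi_0(\chi W)=\Pi_0(\chi W)-\Pi W$ pairs $\chi W$ with $\mathbf S_0'-\mathbf S_x/\chi$ and, in the solitary case, with $\mathbf J(\mathbf S_0-\mathbf S/\chi)$. These functions are $O(\delta+A^{-1})$ in $L^2$. Altogether,
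$$
\|G\|_{H^{-2}}+|\Pi_0(\chi W)|\le C(\delta+A^{-1})Y+C_A\varepsilon .
$$

*Step 3: Fourier transform in time.* Let $\vartheta(t)=\min(1,\operatorname{dist}(t,\mathbb R\setminus[t_0,t_1]))$ and $Z=\vartheta\chi W$. Then
$$
\partial_tZ-\mathcal A_0Z-\vartheta\alpha\,\mathbf S_0'=\vartheta G+\vartheta'\chi W\qquad\text{for }t\in\mathbb R .
$$
We apply (17) to $\widehat Z(\omega)$, with $\widehat{\vartheta\alpha}(\omega)$ in place of $\alpha$, then square and integrate in $\omega$. All the norms are Hilbert norms, so Plancherel's theorem applies. The times at which $0<\vartheta<1$ contribute a multiple of $D^2$. Also $\|W-\chi W\|_*\lesssim A^{-1}Y$. Taking $C_\beta\ge1$, we get
$$
\int_{t_0}^{t_1}\|W\|_*^2dt\le C_2\big(\beta^2+C_\beta^2(\delta+A^{-1})^2\big)\int_{t_0}^{t_1}Y^2dt+C_{A,\beta}(D^2+\varepsilon),
$$
with $C_2$ independent of $A$ and $\beta$. We choose first $\beta$, then $A$, then $\delta_A$, so that the coefficient of $\int Y^2$ is at most $1/(2C_1)$. Combined with (26), this proves (25). ∎

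### 3.3 Asymptotic stability

**Theorem 2.** *Let $\mathbf m+\mathbf S_0$ be the profile of a kink, or of a solitary wave with $\Theta_{cc}>0$, of speed $c_0$. Let $\sigma_-<c_0<\sigma_+$, with $\sigma_\pm$ subsonic for the end state at $\pm\infty$. There are $\delta_0,C>0$ such that every energy solution with*
$$
\delta:=\|\mathbf U(0)-\mathbf m-\mathbf S_0\|\le\delta_0
$$
*can be written on its whole interval of existence as*
$$
\mathbf U(t,x+\xi(t))=\mathbf m+\mathbf S(x;c(t))+W(t,x),
$$
*where $c\equiv c_0$ for a kink, and*
$$
\sup_{t<T_*}\big(\|W\|^2+|c-c_0|^2\big)+\int_0^{T_*}\big(\|W\|_{\rm loc}^2+|\dot c|+|\dot\xi-c|^2\big)dt\le C\delta^2.\tag{27}
$$
*If $T_*=\infty$, then $c(t)$ and $\xi(t)/t$ have a common limit $c_+$, and $W(t)\rightharpoonup0$ in $\mathbb H$. Furthermore, the remainder $Z(t,x)=\mathbf U(t,x)-\mathbf m-\mathbf S(x-\xi(t);c_+)$, with first component $Z_1$, satisfies*
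$$
\sup_{\sigma_-t\le x\le\sigma_+t}|Z_1(t,x)|\to0,\qquad \frac1t\int_t^{2t}\!\!\int_{\sigma_-t'}^{\sigma_+t'}e(Z)\,dx\,dt'\to0\qquad(t\to\infty).\tag{28}
$$

*Proof.* We use (18) with $\varepsilon=0$.

*Step 1: uniform bounds.* Initially, $\|W\|+|c-c_0|\lesssim\delta$. By (8), $\int\mathcal G$ is comparable to $\|W\|^2$ while $W$ and $c-c_0$ are small. For a kink, $\int\mathcal G$ differs from $\mathcal F_{c_0}[\mathbf U]$ by a constant and is conserved.

For a solitary wave, the impulse $P=\int Q(\mathbf U-\mathbf m)=\Theta_c(c)+\int Q(W)$ is conserved. Hence $|c(t)-c(0)|\lesssim\|W(t)\|^2+\delta^2$. Since $\Theta(c)+\int\mathcal G=\mathcal F_0[\mathbf U]+cP$, we also have
$$
\int\mathcal G\,\Big|_0^t=P\,(c(t)-c(0))-\Theta(c(t))+\Theta(c(0))=O(\|W(t)\|^4+\delta^4).
$$
In both cases, a continuity argument gives $\|W\|+|c-c_0|\lesssim\delta$ on $[0,T_*)$.

Proposition 2 now yields $\int_0^{T_*}Y^2dt\le C_A\delta^2$, and (27) follows from (22). When $T_*=\infty$, (27) implies that $c(t)$ and $\xi(t)/t$ converge to the same limit.

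*Step 2: a monotone quantity.* We treat the region to the right of the wave. The left is identical. Choose $\tau_2<0$ and $\tau_1>\tau_0>\sigma_+-c_0$ so that $c_0+\tau$ is subsonic for the right end state whenever $\tau_2\le\tau\le\tau_1$. For $s\ge0$ put
$$
E(t,s)=\int\operatorname{sech}^2\Big(\frac{x-s}A\Big)e(W)\,dx,\qquad 
J(t,s)=\int\tanh\Big(\frac{x-s}A\Big)Q(W)\,dx+C_3\int_t^\infty Y^2dt' .
$$
For $x\ge0$ and such $\tau$, (24) gives $\mathcal T+\tau Q(W)\ge(\gamma-C\delta-Cq^5)e$. For $x\le0$, the weight in $E$ is at most $\chi^2$. In (23), the terms containing $\mathcal G_x$, $\mathbf S_x$ or $R$ are $O(Y^2)$. We fix $A$ large, then $\delta_0$ small and $C_3$ large, and obtain
$$
(\partial_t+\tau\partial_s)J\le-\gamma A^{-1}E\qquad(s\ge0,\ \tau_2\le\tau\le\tau_1).\tag{29}
$$

The function $J$ is bounded. Let $J_\infty$ be its infimum on the cone $\mathcal C=\{0\le s\le\tau_0t\}$. Any given point of $\mathcal C$ can be joined to every point of $\mathcal C$ with sufficiently large $t$ by a segment whose slope lies in $[\tau_2,\tau_1]$. By (29), $J$ does not increase along such segments. Hence $J\to J_\infty$ uniformly in $\mathcal C$ as $t\to\infty$. Integrating (29) again, we find
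$$
\sup_{0\le s\le\tau_0t}\int_t^{t+1}E(t',s)\,dt'\to0,\qquad \sup_{0\le\tau\le\tau_0}\int_t^{2t}E(t',\tau t')\,dt'\to0.\tag{30}
$$

*Step 3: convergence.* Let $(t_n,s_n)\in\mathcal C$ with $t_n\to\infty$, and let $\Psi\in C_c^\infty$. By (19), the functions $t\mapsto\langle W(t,\cdot+s_n),\Psi\rangle$ are uniformly Lipschitz. By (30), their norms in $L^2(t_n,t_n+1)$ tend to zero. Thus $W(t_n,\cdot+s_n)\rightharpoonup0$ in $\mathbb H$, and in particular $w(t_n,s_n)\to0$. This proves that $W(t)\rightharpoonup0$ and that $w\to0$ uniformly in $\mathcal C$.

Integrating the second limit in (30) with respect to $\tau$ gives
$$
\frac1t\int_t^{2t}\!\!\int_0^{\tau_0t'}e(W)\,dx\,dt'\to0 .
$$
For small $\delta_0$ and large $t$ we have $\sigma_+t-\xi(t)\le\tau_0t$. Moreover $\mathbf S(\cdot;c(t))-\mathbf S(\cdot;c_+)\to0$ in $\mathbb H$. This proves (28). ∎

**Remark 1.** For (EK), solitary waves with $\Theta_{cc}<0$ are unstable [1, 2]. So Theorem 2 is sharp, apart from the degenerate case $\Theta_{cc}=0$. The sign of $\Theta_{cc}$ is used only to keep the solution near the wave. When $\Theta_{cc}<0$, the conclusions still hold for solutions that remain within a small distance $\delta$ of the translates of the profile.

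**Remark 2.** Convergence cannot hold for the norm of $\mathbb H$ on the whole line. If $\|W(t)\|\to0$, Step 1 applied backward in time shows that $\mathbf U$ is an exact traveling wave.

### 3.4 Slow modulations

We now let a solitary wave cross a flow that varies slowly, but by an amount of order one.

**Theorem 3.** *Let $\mathbf M\in\mathbf M_\infty+C^\infty([0,T_0];H^\infty)$ solve (9). Assume that its first component stays in a compact subset of $I$, on which $f''>0$ in the case of (EK). Let $\mathbf S(\cdot;c,\mathbf m)$ be a smooth family of solitary waves with $\Theta_{cc}>0$, for $(c,\mathbf m)$ in an open set $\mathcal O$. Let $\Xi$ solve (10) on $[0,T_0]$, with $(\Xi',\mathbf M(T,\Xi))\in\mathcal O$.*

*There are $\varepsilon_0,C>0$ with the following property. If $0<\varepsilon\le\varepsilon_0$ and an energy solution satisfies*
$$
\big\|\mathbf U(0)-\mathbf M(0,\varepsilon\,\cdot)-\mathbf S\big(\cdot-\Xi(0)/\varepsilon;\ \Xi'(0),\mathbf M(0,\Xi(0))\big)\big\|\le\varepsilon,
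$$
*then (18) holds for all $t<T_*$ with $t\le T_0/\varepsilon$, and*
$$
\|W(t)\|\le C\sqrt\varepsilon,\qquad |c(t)-\Xi'(\varepsilon t)|+|\varepsilon\xi(t)-\Xi(\varepsilon t)|\le C\varepsilon.\tag{31}
$$

*Proof.* At $t=0$, the left sides in (31) are $O(\varepsilon)$. We work on the maximal interval where they are at most $\varepsilon^{1/4}$. It suffices to prove (31) on that interval.

*Step 1: a coercive functional.* There is a speed $\sigma_0$ that is uniformly subsonic for all values of $\mathbf M$. One takes $\sigma_0=0$ for (EK), and $\sigma_0$ large for (qKdV).

Let $0\le\chi_0\le1$ be a smooth cutoff equal to $1$ near $0$. We take its support so small that $\Xi'(T)$ is subsonic for $\mathbf M(T,\Xi(T)+X)$ whenever $X\in\operatorname{supp}\chi_0$. Put
$$
\Phi(t,x)=(\sigma_0-\Xi'(\varepsilon t))(1-\chi_0(\varepsilon x)),\qquad \mathcal E(t)=\int\big(\mathcal G+\Phi Q(W)\big)dx .
$$
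The subsonic speeds of a given state form an interval. Hence $c+\Phi$ is uniformly subsonic for $\widetilde{\mathbf M}$.

For $|x|\ge\varepsilon^{-1/2}$, the quadratic part of the density of $\mathcal E$ is therefore bounded below by $\gamma e(W)$. For $|x|\le2\varepsilon^{-1/2}$, it differs from the density of $\frac12\langle\mathbf AW,W\rangle$ by $O(\sqrt\varepsilon\,e(W))$.

Use a partition $\chi_1^2+\chi_2^2=1$ at scale $\varepsilon^{-1/2}$, adapted to these two regions, with $\chi_1=1$ near $0$. It produces errors $O(\sqrt\varepsilon\|W\|^2)$, and $\Pi(\chi_1W)=o(1)\|W\|$. By (8), $\mathcal E$ is comparable to $\|W\|^2$.

*Step 2: its derivative.* By (19) and the skew-symmetry of $\partial_x\mathbf J$,
$$
\frac d{dt}\int\mathcal G=\int(\mathcal G_t-\alpha\mathcal G_x)+\langle\mathsf E\mathcal G[W],\alpha\mathbf S_x+R\rangle.\tag{32}
$$
We have $|\mathcal G_t|\lesssim(\varepsilon+|\dot c|)e$ and $|\mathcal G_x|\lesssim(q^5+\varepsilon)e$. Since $\mathbf{AS}_x=0$, (20) gives
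$$
|\langle\mathsf E\mathcal G[W],\mathbf S_x\rangle|\lesssim\|W\|^2_{\rm loc}+\varepsilon\|W\|_{\rm loc}.
$$
We differentiate the other part of $\mathcal E$ by (23). The derivatives of $\Phi$ are $O(\varepsilon)$, and $q$ is exponentially small on its support. Using (22), we get
$$
|\dot{\mathcal E}|\lesssim\varepsilon\|W\|^2+\|W\|\,\|W\|_{\rm loc}^2+\varepsilon\|W\|_{\rm loc}+\varepsilon^2.\tag{33}
$$

*Step 3: size of the perturbation.* The curve $T\mapsto(\Xi',\mathbf M(T,\Xi))$ is compact. We can thus divide $[0,T_0/\varepsilon]$ into intervals on each of which Proposition 2 applies with one reference wave. Their number and the reference waves do not depend on $\varepsilon$.

On such an interval, starting at $t_0$, put $D(t)=\sup_{[t_0,t]}\|W\|$. By (25), (33) and the Cauchy–Schwarz inequality,
$$
D(t)^2\lesssim\|W(t_0)\|^2+\varepsilon\int_{t_0}^tD^2dt'+\varepsilon^{1/4}D(t)^2+\sqrt\varepsilon\,D(t)+\varepsilon .
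$$
Gronwall's lemma gives $D(t)^2\lesssim\|W(t_0)\|^2+\varepsilon$. After finitely many steps we obtain, on the whole interval under consideration,
$$
\sup\|W\|^2+\int\|W\|_{\rm loc}^2dt\lesssim\varepsilon.\tag{34}
$$

*Step 4: the trajectory.* The expression $\mathsf E\mathcal H[\mathbf V]\cdot\mathbf V_x$ is an exact derivative. Applying this to $\mathbf V=\widetilde{\mathbf M}+\mathbf S$ and to $\mathbf V=\widetilde{\mathbf M}$ gives
$$
-\langle\Gamma,\mathbf S_x\rangle=\langle\Gamma-c\mathbf{JS},\widetilde{\mathbf M}_x\rangle-\langle\partial_x\mathsf E\mathcal H[\widetilde{\mathbf M}],\mathbf S\rangle .
$$
By (6), this equals $\varepsilon\nabla_{\mathbf m}\Theta\cdot\mathbf M_X(\varepsilon t,\varepsilon\xi)+O(\varepsilon^2)$. In the time $T=\varepsilon t$, (21) and (22) therefore give
$$
\frac d{dT}(\varepsilon\xi)=c+\alpha,\qquad \frac d{dT}\Theta_c(c,\mathbf m)=\nabla_{\mathbf m}\Theta(c,\mathbf m)\cdot\mathbf M_X(T,\varepsilon\xi)+O\big(\varepsilon^{-1}\|W\|^2_{\rm loc}+\varepsilon\big).
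$$
By (22) and (34), both $\alpha$ and the last error are $O(\varepsilon)$ in $L^1(dT)$. Since $\Theta_{cc}>0$, the speed $c$ is locally a smooth function of $(\Theta_c,\mathbf m)$. Comparing with (10) by Gronwall's lemma, we obtain (31). ∎

## 4. Application to the Euler–Korteweg system

### 4.1 Constant and quantum capillarities

For the two examples of the introduction, the life span is no restriction.

**Proposition 3.** *Consider (EK) with $\kappa$ constant. Every datum admitted in Theorem 2 gives rise to a global energy solution, and every datum admitted in Theorem 3 gives rise to one that exists up to time $T_0/\varepsilon$. For solitary waves, the same holds when $\kappa=1/(4v^4)$.*

*Proof.* Let $\kappa$ be constant, and subtract from the solution the traveling kink or the constant end state. Denote the first component of the subtracted solution by $v^\flat$. The difference $(w,w_2)$ solves
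$$
\partial_tw=\partial_xw_2,\qquad \partial_tw_2=\partial_x(w-\kappa w_{xx})+\partial_x\big(f'(v^\flat+w)-f'(v^\flat)-w\big).
$$
The linear part generates a bounded group on each $H^{k+1}\times H^k$, $k\ge0$. The last term is locally Lipschitz on these spaces, and obeys tame estimates while $v$ stays in a compact subset of $I$. The local solution in $\mathbb H$ is thus a limit of smooth solutions, hence an energy solution. The bounds (27) and (31) allow us to continue it.

Now let $\kappa=1/(4v^4)$. By Galilean invariance we may assume that the fluid is at rest at infinity, with density $\rho_\infty$. Modifying $F$ outside the relevant range of densities, we may also assume that it is smooth on $[0,\infty)$. For a nonvanishing function $\Psi$, the formulas $\rho=|\Psi|^2$ and $u=\operatorname{Im}(\Psi_x/\Psi)$ transform
$$
i\partial_t\Psi+\tfrac12\partial_x^2\Psi=\big(F'(|\Psi|^2)-F'(\rho_\infty)\big)\Psi\tag{35}
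$$
into (1).

Write $\Psi=\Psi^\flat+z$, where $\Psi^\flat$ is a mollification of the datum. The equation for $z$ has a nonlinearity that is locally Lipschitz on $H^k$, $k\ge1$, with norm at most $C(\|z\|_{L^\infty})(1+\|z\|_{H^k})$. The $H^1$ solution is therefore a limit of smooth solutions, and persists while $\Psi$ is bounded.

The change to the mass coordinate is continuous on $H^1\times L^2$ as long as $\rho$ lies between two positive constants. Indeed, composition with uniformly bi-Lipschitz maps that converge locally uniformly is strongly continuous on $L^2$. We thus obtain an energy solution of (2). The bounds (27) and (31) keep $\rho$ between two positive constants, so this solution can be continued. ∎

In particular, for a van der Waals pressure and constant $\kappa$, every subsonic liquid–vapor interface is asymptotically stable, whether or not mass flows across it.

### 4.2 Dark solitons

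Let $F$ be smooth on $[0,\infty)$. Consider a traveling wave $\Psi_\sigma(x-\sigma t)$ of (35) with nonconstant modulus and no zero. Assume that $|\Psi_\sigma|^2\to\rho_\infty$ and $\Psi_\sigma'\to0$ at infinity, and that $\sigma^2<\rho_\infty F''(\rho_\infty)$.

This is a solitary wave of (2) with subsonic speed $c=\rho_\infty\sigma$. It belongs to a smooth family, which we center so that $|\Psi_\sigma|$ is even. Its moment of instability is
$$
\Theta=\int K(\rho)\rho_x^2\,dx=\int\big(\partial_x|\Psi_\sigma|\big)^2dx .
$$
The condition $d^2\Theta/d\sigma^2>0$ is the usual criterion for orbital stability, namely that the momentum decreases with the speed [12, 21].

**Theorem 4.** *Assume that $d^2\Theta/d\sigma^2>0$ at $\sigma$. If*
$$
\big\||\Psi(0)|-|\Psi_\sigma|\big\|_{H^1}+\Big\|\operatorname{Im}\frac{\partial_x\Psi(0)}{\Psi(0)}-\operatorname{Im}\frac{\Psi_\sigma'}{\Psi_\sigma}\Big\|_{L^2}
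$$
*is small enough, then the solution of (35) is global and never vanishes. There are a speed $\sigma_+$ close to $\sigma$ and real functions $a(t),\vartheta(t)$ such that, as $t\to\infty$,*
$$
\exp(-i\vartheta(t))\,\Psi(t,\cdot+a(t))\longrightarrow\Psi_{\sigma_+}
$$
*locally uniformly, and the $x$-derivatives converge weakly in $L^2(\mathbb R)$.*

*Proof.* The change to the mass coordinate is continuous, so Theorem 2 and the proof of Proposition 3 apply. Put $\sigma_+=c_+/\rho_\infty$. Let $a(t)$ be the position of the particle with mass coordinate $\xi(t)$.

Consider the particle with mass coordinate $\xi(t)+y$. Its position relative to $a(t)$, and the increment of the phase of $\Psi$ from $a(t)$ to that position, are respectively
$$
\int_0^yv(t,\xi(t)+y')\,dy'\qquad\text{and}\qquad\int_0^y(uv)(t,\xi(t)+y')\,dy' .
$$
By Theorem 2, $v(t,\xi(t)+\cdot)$ converges locally uniformly and $u(t,\xi(t)+\cdot)$ converges weakly in $L^2$. Both integrals therefore converge locally uniformly to the corresponding integrals for $\Psi_{\sigma_+}$. The first integral is uniformly bi-Lipschitz in $y$, so its inverse converges locally uniformly as well.

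We choose $\vartheta(t)$ so that the phases agree at $a(t)$. This gives the locally uniform convergence. The derivatives are bounded in $L^2$ by (27), so they converge weakly. ∎

## Appendix A. Coercivity

We recall the argument for (8), which goes back to [16]. The essential spectrum of $L$ is positive, since $g''>0$ at the end states. By Sturm's theorem and $LV'=0$, the operator $L$ has no negative eigenvalue for a kink and exactly one for a solitary wave. The form of $\mathbf A$ has the same index, since for (EK)
$$
\langle\mathbf AW,W\rangle=\langle Lw,w\rangle+\|w_2+cw\|^2_{L^2}.
$$

For a solitary wave with $\Theta_{cc}>0$, (7) shows that $\mathbf S_c$ is a negative direction. The condition $\langle W,\mathbf{JS}\rangle=0$ says that $W$ is $\mathbf A$-orthogonal to this direction. The form is therefore nonnegative on that hyperplane, where it vanishes only on $\ker\mathbf A$.

For both kinds of wave, the form is thus positive on $\ker\Pi\setminus\{0\}$. It is a compact perturbation of a coercive form on $\mathbb H$, and (8) follows. The constant is locally uniform in the parameters.

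## Appendix B. Identities for energy solutions

Identities (23) and (32) were derived for smooth functions. To extend (23), take $\Phi$ compactly supported in $x$, put $\mathbf U^a=\widetilde{\mathbf M}+\mathbf S$, and expand in the moving frame
$$
Q(W)=Q(\mathbf U)-\mathbf U\cdot\mathbf J\mathbf U^a+Q(\mathbf U^a).
$$
After integration against $\Phi$, the first term is differentiated by (4), the second by (3), and the third is explicit.

At a fixed time, and for fixed values of $\xi,c,\dot\xi,\dot c$, the result is a continuous functional of $W\in\mathbb H$. So is the right side of (23). The two functionals agree for smooth $W$, by the integrations by parts of Section 3.1. They therefore agree on $\mathbb H$. The support condition is removed by dominated convergence in the time-integrated identity.

The same argument proves (32). Indeed, $\int\mathcal G$ is the sum of the conserved energy, $c(t)$ times the conserved impulse, a term linear in $\mathbf U-\mathbf M_\infty$ with a coefficient in $H^\infty$, and an explicit function of the parameters.
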